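# Arbitrary dynamics on the global attractor of the planar Navier–Stokes problem with a steady force

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study what the incompressible Navier–Stokes problem with no-slip walls can do when its data are not small. We prove that every $C^1$ vector field pointing into a ball of $\mathbb R^d$ is reproduced, up to an arbitrarily small $C^1$ error, by the two-dimensional equations on a suitable polygon with a smooth, time-independent force. The result is global: the invariant manifold that carries the field contains the global attractor, hence every steady solution. It follows that the planar equations have hyperbolic strange attractors of arbitrarily large dimension, even when the steady solution is unique. The Reynolds number based on the kinetic energy can be made arbitrarily small.

## 1 Introduction

This paper shows that the global attractor of the planar Navier–Stokes equations with a steady force can carry any finite-dimensional dissipative dynamics, up to a small perturbation. In particular, these equations can be chaotic.

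By a polygon we mean a bounded connected Lipschitz polygonal domain $\Omega\subset\mathbb R^2$, possibly with holes. Given a viscosity $\nu>0$ and a force $f\in L^2(\Omega)^2$ independent of time, we consider

$$\partial_tu-\nu\Delta u+(u\cdot\nabla)u+\nabla p=f,\quad \operatorname{div}u=0\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega. \tag{1}$$

With $V(\Omega):=\{v\in H^1_0(\Omega)^2:\operatorname{div}v=0\}$, the weak formulation is

$$(\partial_tu,v)+\nu a(u,v)+B(u,u,v)=(f,v)\qquad\forall v\in V(\Omega), \tag{2}$$

where $a(u,v):=\int\nabla u:\nabla v$ and $B(w,u,v):=\int(w\cdot\nabla)u\cdot v$.

For small data, a unique steady solution attracts all flows. For general data, steady solutions exist and are generically finite in number [8], and nonsingular ones can be approximated at the optimal rate [3]. The analysis of a Hybrid High-Order (HHO) method by Di Pietro and Krell [5], which is our starting point, reflects this division. It gives uniqueness and error estimates for small data. For general data it gives convergence of a subsequence, and of the whole sequence if the steady solution is unique. These results leave open what the steady solutions and the flows around them can look like, and whether a computed steady solution describes the flow at all.

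Ruelle and Takens [19] proposed that viscous flows settle on strange attractors. Rigorous results for (1) include secondary steady flows [26] and computer-assisted periodic solutions [2]. Chaos is known for stochastically forced Galerkin truncations [1]. We know of no proof of chaos for (1) itself with a steady force.

The closest works realize prescribed vector fields in other equations. Poláčik [17] treated scalar parabolic equations. Vakulenko treated reaction–diffusion systems [24] and Boussinesq convection [25], where the temperature equation provides the controls. Tao [21] and Torres de Lizaur [23] treated the Euler equations on manifolds of high dimension. The Turing-complete viscous flows of [6, 16] concern particle paths, and use an adapted metric or a time-dependent force.

Our main result, Theorem 9, has three features:

- (i) it concerns the unmodified equations in the Euclidean plane, with no-slip walls;
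- (ii) it describes the entire global attractor;
- (iii) it holds with $\|u\|_{L^2}/\nu$ arbitrarily small on the attractor.

The domain and the force depend on the prescribed field. Corollaries 10 and 11 give the consequences for steady solutions and for chaos.

The main obstacle is (ii). The energy method controls all solutions, but it normally fails well before any instability appears. We construct a flow for which the two thresholds asymptotically coincide: a very weak vortex around a very small obstacle. Copies of this vortex are placed at the crossings of long channel loops, which lets us prescribe the couplings between their neutral modes.

Several ideas come from elsewhere. The realization of vector fields on invariant manifolds follows [17], and the use of a neural network follows [9, 24]. The shifted energy of Section 4.1 is the background method of Hopf, see [4]. That a weak swirl acts across exponentially separated scales is visible in Maekawa's stability analysis [15].

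Section 2 fixes the notation and recalls two results on invariant manifolds. Section 3 constructs the domain and the force and states their properties. Section 4 proves the main results. The proofs of the properties are collected in Section 5.

## 2 Setting and basic results

By scaling we take $\nu=1$. Fields are extended by zero. We write $|\cdot|_p$ for the $L^p$-norm, $\|v\|:=|\nabla v|_2$, and $\omega_v:=\partial_1v_2-\partial_2v_1$, so that $\|v\|=|\omega_v|_2$ on $V(\Omega)$. We identify $\mathbb R^2$ with $\mathbb C$, keeping the dot for the Euclidean product. In polar coordinates $(r,\theta)$ we set $e_\theta:=ie^{i\theta}$, and $\nabla^\perp:=i\nabla$. The closed ball of radius $R$ is $\mathbb B_R$.

Recall that $B(w,u,v)=-B(w,v,u)$. The linearization of $B$ at a compactly supported solenoidal field $U$ is

$$\mathcal B_U(w,v):=B(U,w,v)+B(w,U,v)=-\int U\cdot(\nabla v+\nabla v^{\rm T})w. \tag{3}$$

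Weak solutions of (2) are unique and satisfy the energy equality. They form a continuous, asymptotically compact semiflow on the $L^2$-closure $H$ of $V(\Omega)$. Its *global attractor* $\mathcal A$ is compact, attracts bounded sets, and is the union of the complete trajectories that are bounded in $H$ [13, 18, 22].

The first lemma is the Lyapunov–Perron construction [10, Section 6.1], whose proof uses only the stated bounds.

**Lemma 1 (Invariant graphs).** *Let $Z$ be a Hilbert space embedded in a Banach space $Z^-$. Let $e^{-tA}$ be a strongly continuous semigroup on $Z$ that extends to $Z^-$, with*

$$\|e^{-tA}\|_{Z\to Z}\le C_0e^{-t/C_0},\qquad \|e^{-tA}\|_{Z^-\to Z}\le C_0t^{-5/6}e^{-t/C_0}. \tag{4}$$

*Let $P:\mathbb R^N\times Z\to\mathbb R^N$ and $Q:\mathbb R^N\times Z\to Z^-$ have $C^2$-norm at most $C_0$. For $\tau$ small, depending only on $C_0$, the system*

$$\dot\xi=\tau P(\xi,\eta),\qquad\dot\eta+A\eta=\tau Q(\xi,\eta)$$

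*has an invariant $C^1$ graph $\eta=\Gamma(\xi)$ with $\|\Gamma\|_{C^1}\le C(C_0)\tau$. The graph contains every complete solution with $\eta$ bounded.*

The second lemma is the persistence of normally attracting manifolds [7, 11].

**Lemma 2 (Singular perturbations).** *Let $(P,Q)$ be a smooth field on $\mathbb R^d\times\mathbb R^k$, with the symmetric part of $\partial_YQ$ uniformly positive definite. Let $Y=\Gamma_0(X)$ solve $Q(X,Y)=0$, and let $(P_\mu,Q_\mu)\to(P,Q)$ in $C^1_{\rm loc}$ as $\mu\to\infty$. For each $R$ there are maps $\Gamma_\mu\to\Gamma_0$ in $C^1(\mathbb B_{R+1})$ such that, for large $\mu$, the graph of $\Gamma_\mu$ is tangent to $(P_\mu,-\mu Q_\mu)$ and contains all its complete orbits lying in $\mathbb B_R\times\mathbb B_R$.*

The construction has two small parameters, $\alpha$ and $\tau$. Constants, including those in $O(\cdot)$, are independent of both.

## 3 Construction

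### 3.1 The cross and its Stokeslets

Let $G_0:=\{|x_1|<1\}\cup\{|x_2|<1\}$. Its *arms* are the four components of $G_0\setminus[-2,2]^2$. The Poiseuille flow of flux $q$ along $e_1$ is $\mathsf P=\frac34q(1-x_2^2)e_1$. If $v$ is solenoidal, vanishes on the walls and has flux $q(v)$, then on each cross-section

$$\int_{-1}^1\nabla\mathsf P:\nabla v\,dx_2=\tfrac32\,q\,q(v). \tag{5}$$

We measure the fluxes $q^E,q^W$ in the horizontal arms along $e_1$, and $q^N,q^S$ in the vertical arms along $e_2$. Conservation of mass reads $q^E-q^W+q^N-q^S=0$. Set $\bar q:=\frac12(q^E+q^W,\,q^N+q^S)$.

Fix Lipschitz solenoidal fields $h(q)$, linear in $q$, that vanish on $\partial G_0$ and in the unit disc and are Poiseuille flows with these fluxes in the arms. We take $h(q)$ odd in $x$ when $\bar q=0$. Elements $v$ of $V(G_0)$ have zero flux, so by (5) the integral $a(v,h(q))$ reduces to one over $[-2,2]^2$.

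Fix a smooth $\beta_0:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[1,\infty)$. For $\xi\in\mathbb R^2$ let

$$\widehat\Phi_\xi:=\tfrac1{4\pi}\nabla^\perp\big(\beta_0(-\log r)\,r\log r\;\xi\cdot e_\theta\big).$$

This field solves the Stokes equations for $0<r<1/e$. The *Stokeslet* $\Phi_\xi$ is the field in $\widehat\Phi_\xi+V(G_0)$ with $a(\Phi_\xi,v)=0$ for all $v\in V(G_0)$ that vanish near the origin. It exists by the Lax–Milgram lemma and is unique because a point has zero capacity. It is even, and near the origin

$$\Phi_\xi=\tfrac1{4\pi}\big(\xi\log r+(\xi\cdot e_\theta)e_\theta\big)+\text{an analytic field}. \tag{6}$$

By symmetry, $(\Phi_\xi,\Phi_{\xi'})=M\,\xi\cdot\xi'$ for some $M>0$. Section 5.1 proves the following.

**Proposition 3 (Properties of the Stokeslets).**

1) *Coupling with the arms. There is $\varpi>0$ such that $a(\Phi_\xi,h(q))=\varpi\,\xi\cdot\bar q$.*

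2) *Controllability. For every real $2\times2$ matrix $D$ there is a solenoidal $W\in C_c^\infty(G_0\setminus\{0\})^2$ with $\mathcal B_W(\Phi_\xi,\Phi_{\xi'})=D\xi\cdot\xi'$.*

Taking $D=-I$ gives a field $\psi$ such that

$$B(\Phi_\xi,\Phi_\xi,\psi)=|\xi|^2. \tag{7}$$

### 3.2 The neutral vortex

Let $\rho:=e^{-1/\alpha}$, $G:=G_0\setminus[-\rho/2,\rho/2]^2$, $K:=G\cap(-2,2)^2$ and $\|v\|_K:=\|\nabla v\|_{L^2(K)}$. Section 5.2 proves the following.

**Proposition 4 (Properties of the vortex).** *For small $\alpha$ there are an odd solenoidal field $U_\alpha\in C_c^\infty(\{\rho<r<1\})^2$ with $|U_\alpha|_2\le C\alpha^{1/2}$, and linear maps $v\mapsto\ell(v)\in\mathbb R^2$ and $\xi\mapsto\phi_\xi\in V(G)$, with the properties below. We write $L:=a+\mathcal B_{U_\alpha}$.*

1) *Local bounds. For solenoidal $w,v\in H^1(K)^2$ vanishing on $\partial G\cap\partial K$, we have $|\ell(v)|\le C\|v\|_K$ and*

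$$|\mathcal B_{U_\alpha}(w,v)|+\alpha^{-1}|\mathcal B_{U_\alpha}(w,v)-\mathcal B_{U_\alpha}(v,w)|\le C\|w\|_K\|v\|_K.$$

*If $\ell(v)=0$, which holds for odd $v$, then*

$$\mathcal B_{U_\alpha}(v,v)\ge-\tfrac58\int_K\omega_v^2-C\alpha^{1/2}\|v\|_K^2.$$

2) *Neutral modes. The field $\phi_\xi$ is even, and $L(\phi_\xi,v)=0$ for all $v\in V(G)$. Both $\|\phi_\xi\|$ and $|\ell(\phi_\xi)|$ are comparable to $\alpha^{-1/2}|\xi|$. Moreover $\phi_\xi=\widehat\phi_\xi+y_\xi$, where $\widehat\phi_\xi$ is supported in the unit disc and*

$$|\widehat\phi_\xi|\le C|\xi|(1+|\log r|),\qquad|\nabla\widehat\phi_\xi|\le C|\xi|/r,\qquad\|y_\xi\|\le C|\xi|.$$

*As $\alpha\to0$, $\phi_\xi\to\Phi_\xi$ strongly in $L^2$, and weakly in $H^1$ away from the origin.*

3) *Cubic term. There is an odd $\chi_\xi\in V(G)$, quadratic in $\xi$, such that $\|\chi_\xi\|\le C|\xi|^2$ and $L(\chi_\xi,v)=-B(\phi_\xi,\phi_\xi,v)$ for all $v\in V(G)$. Along a sequence $\alpha\to0$,*

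$$B(\phi_\xi,\chi_\xi,\phi_{\xi'})+B(\chi_\xi,\phi_\xi,\phi_{\xi'})\to\mathcal C(\xi)\cdot\xi',$$

*where $\mathcal C$ is a homogeneous cubic map with $\mathcal C(\xi)\cdot\xi\ge|\xi|^4/C$.*

4) *Decay. For $|\xi|\le1$ and $k\ge2$, the $H^1$-norms of $\phi_\xi$ and $\chi_\xi$ outside $[-k,k]^2$ are at most $Ce^{-k/C}$.*

A field with zero flux in an arm is $\nabla^\perp$ of a stream function that vanishes on both walls. We define the truncation $T_k$ by multiplying this stream function by a cutoff that falls from $1$ to $0$ between the distances $k$ and $k+1$, in the same way in each arm. By the Poincaré inequality, $T_k$ is bounded in $H^1$ on that segment. It preserves parity.

### 3.3 The network

Fix $n\ge1$. For $1\le i\le n$, the $i$th *horizontal loop* is the boundary of the rectangle

$$[\tau^{-2}-\tau^{-1},\,2n\tau^{-2}+\tau^{-1}]\times[(2i-1)\tau^{-2},\,2i\tau^{-2}].$$

The *vertical loops* are obtained by exchanging the coordinates. The loops cross at the *sites* $S\in\mathcal S:=\tau^{-2}\{1,\dots,2n\}^2$. The polygon $\Omega$ consists of the points at sup-distance less than $1$ from a loop, with the square $S+[-\rho/2,\rho/2]^2$ removed at each site. Thus $\Omega$ is a translate of $G$ near each site, and consecutive sites are joined by channels of length $\tau^{-2}+O(\tau^{-1})$.

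For $v\in V(\Omega)$, let $q(v)$ be the vector of its fluxes through the channels. It lies in the Euclidean space $\mathcal Q$ of flux vectors that conserve mass at each site. Define $J:\mathcal Q\to(\mathbb R^2)^{\mathcal S}$ by $(Jq)_S:=\bar q_S$. Each channel has two ends, so

$$|q|^2=|Jq|^2+\tfrac12\sum_{S}(q_S^E-q_S^W)^2. \tag{8}$$

We choose $\alpha=\alpha(\tau)$ in the sequence of Proposition 4, so small that

$$\alpha^{1/2}\le\tau^3,\qquad|a(\phi_\xi,h(q))-\varpi\,\xi\cdot\bar q|\le\tau^3|\xi||q|. \tag{9}$$

For $\xi\in(\mathbb R^2)^{\mathcal S}$ set

$$\phi(\xi):=\sum_S(T_{1/(2\tau)}\phi_{\xi_S})(\cdot-S),\qquad\mathcal L:=a+\sum_S\mathcal B_{U_\alpha(\cdot-S)}.$$

Let $V_0\subset V(\Omega)$ be the common kernel of the translates of $\ell$ to the sites. Each $w\in V(\Omega)$ is uniquely $\phi(\xi)+z$ with $z\in V_0$, and we define

$$\|w\|_*^2:=|\xi|^2+\|z\|^2.$$

Section 5.3 proves the following.

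**Proposition 5 (Properties of the network).** *For small $\tau$ and all $w,v\in V(\Omega)$, the following hold.*

1) *Embeddings. We have $\|w\|_*\le C\|w\|$ and*

$$|w|_2+|w|_8+\tau^{-1}|q(w)|\le C\|w\|_*,\qquad|(w\cdot\nabla)v|_{4/3}\le C\|w\|_*\|v\|_*.$$

2) *Modes. Both $\mathcal L(\phi(\xi),v)$ and $\mathcal L(v,\phi(\xi))$ equal $\varpi\,\xi\cdot Jq(v)+O(\tau^3)|\xi|\|v\|_*$.*

3) *Stability and boundedness. We have $|\mathcal L(w,v)|\le C\|w\|_*\|v\|_*$. For $w=\phi(\xi)+z$ with $z\in V_0$,*

$$\mathcal L(w,w)\ge\tfrac18\|z\|^2-C\tau^2|\xi|^2.$$

4) *Correctors. Fix $\xi,\xi'$ and write $\phi=\phi(\xi)$, $\phi'=\phi(\xi')$. There is $\zeta_0\in V(\Omega)$ with $\|\zeta_0\|_*\le C$, $(\zeta_0,\phi')=O(\tau)$ and $q(\zeta_0)=-\frac23\varpi\tau J^{\rm T}\xi$, such that*

$$\mathcal L(\zeta_0,v)=-\tau^{-1}\mathcal L(\phi,v)-B(\phi,\phi,v)+O(\tau)\|v\|_*,$$

$$B(\phi,\zeta_0,\phi')+B(\zeta_0,\phi,\phi')\to\sum_S\mathcal C(\xi_S)\cdot\xi'_S\quad\text{as }\tau\to0.$$

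### 3.4 The force

Fix matrices $D_S$ and vectors $b_S\in\mathbb R^2$ for $S\in\mathcal S$. Let $W_S$ be given by Proposition 3 for $D_S$, and choose $g_S\in C_c^\infty(G_0\setminus\{0\})^2$ with $(g_S,\Phi_\xi)=b_S\cdot\xi$. Let $W$, $g$ and $\Psi$ be the sums over the sites of the translates of $W_S$, $g_S$ and $\psi$. For small $\tau$ they are compactly supported in $\Omega$. Set

$$U:=\sum_SU_\alpha(\cdot-S)+\tau^2W,\qquad f:=-\Delta U+(U\cdot\nabla)U+\tau^3g.$$

Then $u$ solves (2) if and only if $w:=u-U$ satisfies

$$(\partial_tw,v)+\mathcal L(w,v)+\tau^2\mathcal B_W(w,v)+B(w,w,v)=\tau^3(g,v)\qquad\forall v\in V(\Omega). \tag{10}$$

## 4 Analysis of the dynamics

### 4.1 Reduction to a cubic system

**Definition 6 (Realizable field).** A $C^1$ field $F$ on $\mathbb R^d$ is *realizable* if there is $R_0$ with the following property. For all $R>R_0$ and $\varepsilon>0$ there are a polygon $\Omega$, a force $f\in C_c^\infty(\Omega)^2$, a number $c>0$, a $C^1$ field $\widetilde F$ on $\mathbb B_R$ and a $C^1$ embedding $\iota:\mathbb B_R\to V(\Omega)$ such that:

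- (a) $\|\widetilde F-F\|_{C^1(\mathbb B_R)}\le\varepsilon$ and $\sup|\iota|_2\le\varepsilon$;
- (b) $\iota$ maps solutions of $\dot X=c\widetilde F(X)$ in $\mathbb B_R$ to solutions of (2);
- (c) $\mathcal A\subset\iota(\mathbb B_{R_0})$.

By uniqueness for (2), each complete trajectory in $\mathcal A$ is then the image of a complete orbit in $\mathbb B_{R_0}$. Realizability is preserved by linear changes of variables and by multiplication by positive constants.

**Theorem 7 (Reduction).** *For all $n$, $D_S$ and $b_S$, the following field on $(\mathbb R^2)^{\mathcal S}$ is realizable:*

$$\mathcal F(\xi)_S:=-\mathcal C(\xi_S)-D_S\xi_S+\tfrac23\varpi^2(JJ^{\rm T}\xi)_S+b_S.$$

*Proof.* We bound the attractor in Step 1, separate the slow and fast variables in Step 2, and identify the slow field in Step 3. Step 4 places the attractor on an invariant graph.

**Step 1.** *Global bound.* Let $w=\phi(\xi)+z$, with $z\in V_0$, be a complete solution of (10) that is bounded in $H$. By (7) and Propositions 4 and 5, for small $\tau$,

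$$B(w,w,\Psi)\ge\tfrac12|\xi|^2-C\|z\|^2,\qquad|\mathcal L(w,\Psi)|\le C\|z\|+C\tau^3|\xi|.$$

The second bound uses $q(\Psi)=0$. Test (10) with $w+\kappa\tau^2\Psi$ and let $E:=\frac12|w+\kappa\tau^2\Psi|_2^2$. For $\kappa\ge1$ with $\kappa\tau\le1$ we obtain

$$\dot E+\big(\tfrac18-C\kappa\tau^2\big)\|z\|^2+\big(\tfrac\kappa2-C\big)\tau^2|\xi|^2\le C\kappa\tau^2\|z\|+C\tau^3|\xi|+C\tau^4,$$

with $C$ independent of $\kappa$. Fix $\kappa$ large and then take $\tau$ small. Young's inequality gives

$$\dot E+\tfrac1{16}\|z\|^2+\tau^2|\xi|^2\le C\tau^4.$$

Since $E\le C(\|w\|_*^2+\tau^4)$, it follows that $\dot E+\tau^2E/C\le C\tau^4$. As $E$ is bounded on $\mathbb R$, we get $E\le C\tau^2$. Using also $|\xi|\le C(|w|_2+\|z\|)$, we conclude that for all $t$

$$|w(t)|_2\le C\tau,\qquad\int_t^{t+1}\|w\|_*^2\le C\tau^2. \tag{11}$$

**Step 2.** *Slow and fast variables.* Let $Z\subset V(\Omega)$ be the $L^2$-orthogonal complement of the range of $\phi$, with the norm $\|\cdot\|_*$. If $\phi(\xi)+z\in Z$ with $z\in V_0$, then $|\xi|\le C|z|_2\le C\|z\|$. By Proposition 5, $\mathcal L$ is therefore uniformly bounded and coercive on $Z$.

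Let $A$ be the associated operator. The theory of coercive forms [20, Section 3.6] gives uniform bounds

$$\|e^{-tA}v\|_*\le Ce^{-t/C}\min\big(\|v\|_*,\,t^{-1/2}|v|_2\big),$$

and the same bounds for the adjoint. Since $|v|_4\le C|v|_2^{1/3}\|v\|_*^{2/3}$, duality bounds $e^{-tA}$ from $L^{4/3}$ to $L^2$ by $Ct^{-1/3}$. Hence (4) holds, with $Z^-$ the space of functionals on $Z$ represented by $L^{4/3}+L^2$.

Write $\phi=\phi(\xi)$ and define $\zeta(\xi)\in Z$ by

$$\mathcal L(\zeta(\xi),v)=-\tau^{-1}\mathcal L(\phi,v)-B(\phi,\phi,v)\qquad\forall v\in Z.$$

This is a quadratic polynomial in $\xi$ with uniformly bounded coefficients. From now on $\xi$ and $\eta\in Z$ denote the variables determined by

$$w=\tau\phi(\xi)+\tau^2y,\qquad y:=\zeta(\xi)+\eta.$$

For $\phi'=\phi(\xi')$ we have $B(\phi,\phi,\phi')=0$, because the modes are even and different sites have disjoint supports. Testing (10) with $\phi'$ gives

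$$\begin{aligned}\tau^{-2}(\phi(\dot\xi),\phi')={}&(g,\phi')-\tau^{-2}\mathcal L(\phi,\phi')-\tau^{-1}\mathcal L(y,\phi')-\mathcal B_W(\phi+\tau y,\phi')\\&-B(\phi,y,\phi')-B(y,\phi,\phi')-\tau B(y,y,\phi').\end{aligned} \tag{12}$$

Testing with $v\in Z$ gives

$$\begin{aligned}(\dot\eta,v)+\mathcal L(\eta,v)={}&\tau\big[(g,v)-\mathcal B_W(\phi+\tau y,v)-B(\phi,y,v)-B(y,\phi,v)\big]\\&-\tau^2B(y,y,v)-(\zeta'(\xi)\dot\xi,v).\end{aligned}$$

By Proposition 5, these equations take the form

$$\dot\xi=\tau^2P(\xi,\eta),\qquad\dot\eta+A\eta=\tau Q(\xi,\eta), \tag{13}$$

where $P$ and $Q$ are polynomial maps with uniformly bounded coefficients and $Q$ takes values in $Z^-$. For bounded $\xi$,

$$|P|+\|Q\|_{Z^-}\le C(1+\|\eta\|_*+\tau\|\eta\|_*^2). \tag{14}$$

**Step 3.** *The slow field.* The field $\zeta_0$ of Proposition 5 is within $O(\tau)$ of $Z$ and solves the equation for $\zeta(\xi)$ up to $O(\tau)$. Coercivity gives $\|\zeta(\xi)-\zeta_0\|_*=O(\tau)$. Hence

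$$q(\zeta(\xi))=-\tfrac23\varpi\tau J^{\rm T}\xi+O(\tau^2),\qquad\tau^{-1}\mathcal L(\zeta(\xi),\phi')\to-\tfrac23\varpi^2\,JJ^{\rm T}\xi\cdot\xi'.$$

Moreover, $\mathcal L(\phi,\phi')=O(\tau^3)$ and

$$(\phi,\phi')\to M\xi\cdot\xi',\qquad\mathcal B_W(\phi,\phi')\to\sum_SD_S\xi_S\cdot\xi'_S,\qquad(g,\phi')\to b\cdot\xi'.$$

Inserting these limits in (12) shows that $MP(\xi,0)\to\mathcal F(\xi)$. The degree is bounded, so the convergence holds in $C^1_{\rm loc}$.

**Step 4.** *The invariant graph.* On the attractor, (11) gives $|\xi(t)|\le R_0$ for all $t$, with $R_0$ independent of $\tau$. It also gives arbitrarily early times $t_0$ with $\|\eta(t_0)\|_*\le C_1/\tau$. By (4), system (13) has a local mild solution from $t_0$ that is continuous in $Z$. It coincides with the weak solution by uniqueness.

While $\|\eta\|_*\le2C_0C_1/\tau$, estimate (14) bounds $\tau Q$ by a constant. Duhamel's formula then yields

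$$\|\eta(t)\|_*\le C_0C_1\tau^{-1}e^{-(t-t_0)/C_0}+C.$$

For small $\tau$ the value $2C_0C_1/\tau$ is never reached. Letting $t_0\to-\infty$ gives $\|\eta\|_*\le C$ on the attractor.

Given $R>R_0$, cut off $P$ and $Q$ outside a fixed ball containing $\{|\xi|\le R,\ \|\eta\|_*\le C\}$ and apply Lemma 1. The attractor lies on the graph of $\Gamma$, and $\|\Gamma\|_{C^1}=O(\tau)$. For small $\tau$, Definition 6 holds with

$$\iota(\xi):=U+\tau\phi(\xi)+\tau^2\big(\zeta(\xi)+\Gamma(\xi)\big),\qquad\widetilde F(\xi):=MP(\xi,\Gamma(\xi)),\qquad c:=\tau^2/M.$$

Indeed, $\iota$ is an embedding because $\xi$ is recovered by orthogonal projection, and $|\iota|_2=O(\tau)$. ∎

### 4.2 Realization of arbitrary vector fields

**Lemma 8 (Passage to the limit).** *In the setting of Lemma 2, suppose that the fields $F_\mu:=(P_\mu,-\mu Q_\mu)$ are realizable, and that their bounded complete orbits lie in one compact set. Then $X\mapsto P(X,\Gamma_0(X))$ is realizable. The case $k=0$ of an ordinary limit is allowed.*

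*Proof.* Let the compact set lie in the interior of $\mathbb B_{R_1}$. Realize $F_\mu$ on a ball of radius at least $\mu$, with accuracy $\varepsilon_\mu\le1/\mu$.

For fixed $\mu$, let $R_0(\mu)$ be the radius in Definition 6. As $\varepsilon_\mu\to0$, complete orbits of $\widetilde F_\mu$ in $\mathbb B_{R_0(\mu)}$ accumulate only on bounded complete orbits of $F_\mu$, by the Arzelà–Ascoli theorem. We may thus assume that they lie in $\mathbb B_{R_1}$.

The fields $\widetilde F_\mu$ satisfy the assumptions of Lemma 2 with the same limit. Composing their embeddings with $X\mapsto(X,\Gamma_\mu(X))$ proves the claim, with $R_0=R_1$. ∎

**Theorem 9 (Arbitrary dynamics on the global attractor).** *Let $F$ be a $C^1$ field on $\mathbb B_1\subset\mathbb R^d$ with $F(X)\cdot X<0$ for $|X|=1$, and let $\nu,\varepsilon>0$. There are a polygon $\Omega\subset\mathbb R^2$, a force $f\in C_c^\infty(\Omega)^2$, a number $c>0$, an inward-pointing $C^1$ field $\widetilde F$ on $\mathbb B_1$ and a $C^1$ embedding $\iota:\mathbb B_1\to V(\Omega)$ such that:*

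1) *$\|\widetilde F-F\|_{C^1(\mathbb B_1)}\le\varepsilon$;*

2) *$\iota(X(t))$ solves (1) whenever $\dot X=c\widetilde F(X)$;*

3) *the global attractor of (1) is the image under $\iota$ of the union of the complete orbits of $\widetilde F$ in $\mathbb B_1$;*

4) *$\|u\|_{L^2(\Omega)}\le\varepsilon\nu$ for every $u$ in the global attractor.*

*Proof.* We apply Lemma 8 four times, starting from Theorem 7.

**Step 1.** *One variable per loop.* By (8), the matrix $N:=\frac23\varpi^2(I-JJ^{\rm T})$ is symmetric and nonnegative. Its kernel is the image under $J$ of the flux vectors that are constant along each loop. It thus consists of the vectors $\xi_S=\Sigma_S(X_i,Y_j)$ with $X,Y\in\mathbb R^n$. Here $S$ lies on the $i$th horizontal and the $j$th vertical loop, and the diagonal sign matrix $\Sigma_S$ records their directions at $S$.

In Theorem 7 take $D_S=\frac23\varpi^2I+\mu^{-1}E_S$, replace $b$ by $\mu^{-3/2}b$, and rescale $\xi$ by $\mu^{-1/2}$. This shows that

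$$\dot\xi_S=-\mu(N\xi)_S-E_S\xi_S-\mathcal C(\xi_S)+b_S$$

is realizable. Multiplying by $\xi$ bounds its bounded complete orbits uniformly in $\mu$. By Lemma 8, the orthogonal projection of the system onto $\ker N$ is realizable. This projection is a signed average over the $4n$ sites of each loop.

Given $n\times n$ matrices $A,A'$, a number $\kappa$ and a vector $b\in\mathbb R^n$, choose

$$E_S=\Sigma_S\begin{pmatrix}0&-nA_{ij}\\-nA'_{ji}&\kappa\end{pmatrix}\Sigma_S,\qquad b_S=\Sigma_S(b_i,0).$$

The projected system is

$$\dot X=AY+b-\mathsf c(X,Y),\qquad\dot Y=A'X-\kappa Y-\mathsf c'(X,Y). \tag{15}$$

The map $(\mathsf c,\mathsf c')$ is a homogeneous cubic with $X\cdot\mathsf c+Y\cdot\mathsf c'\ge|(X,Y)|^4/C$. Also $\mathsf c_i(X,0)=\gamma_0X_i^3$, where $\gamma_0:=\mathcal C(e_1)\cdot e_1>0$.

**Step 2.** *Arbitrary linear couplings.* In (15) replace $A$ by $\mu A$ and take $A'=\mu I$, $\kappa=\mu^2$. Multiplying by $(X,Y)$ bounds the bounded complete orbits uniformly, because $\mu(AY+Y)\cdot X-\mu^2|Y|^2\le C|X|^2$. For $\widehat Y:=\mu Y$ the system reads

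$$\dot X=A\widehat Y+b-\mathsf c(X,\widehat Y/\mu),\qquad\dot{\widehat Y}=-\mu^2\big(\widehat Y-X+\mu^{-1}\mathsf c'(X,\widehat Y/\mu)\big).$$

The second equation shows that $\widehat Y$ is uniformly bounded as well. By Lemma 8 and a rescaling, every system

$$\dot X=AX+b-X^3 \tag{16}$$

is realizable. Cubes are taken componentwise.

**Step 3.** *Neural networks.* Let $a_j,c_j\in\mathbb R^d$ and $b_j\in\mathbb R$ for $1\le j\le k$. Consider

$$\dot X=-X+\sum_jc_jY_j-\mu^{-1}X^3,\qquad\dot Y_j=-\mu\big(Y_j+Y_j^3-a_j\cdot X-b_j\big).$$

In the variables $(X/\mu,Y)$, this field is $\mu$ times a field of the form (16). On a bounded complete orbit,

$$\sup|X|\le C\sup|Y|,\qquad\sup|Y|^3\le C(1+\sup|X|),$$

so these orbits are uniformly bounded. Let $\varsigma$ be the inverse of $y\mapsto y+y^3$. By Lemma 8, every field

$$-X+\sum_jc_j\,\varsigma(a_j\cdot X+b_j) \tag{17}$$

is realizable.

**Step 4.** *Approximation.* We may assume that $F$ is smooth. Extend it to $\mathbb R^d$ so that $F(X)\cdot X<0$ for $|X|\ge1$ and $F_0:=F+\mathrm{Id}$ has compact support. Write $F_0(X)=\int\widehat F_0(k)e^{ik\cdot X}dk$.

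All derivatives of $\varsigma$ of positive order are bounded, and $|\varsigma''(s)|+|\varsigma'''(s)|\le C(1+|s|)^{-5/3}$. Choose $s_0\ne0$ with $\mathsf m:=\int\varsigma''(b)e^{-is_0b}\,db\neq0$. As in [12],

$$F_0(X)=\operatorname{Re}\ \mathsf m^{-1}\iint\widehat F_0(k)\,e^{-is_0b}\,\varsigma''(s_0^{-1}k\cdot X+b)\,db\,dk.$$

Truncated Riemann sums of this integral converge in $C^1_{\rm loc}$. They are uniformly bounded on $\mathbb R^d$, by the decay of $\varsigma''$ and $\widehat F_0$. In each finite sum, replace $\varsigma''$ by a second difference quotient of $\varsigma$, which approximates it in $C^1(\mathbb R)$.

We obtain fields of the form (17) that converge to $F$ in $C^1_{\rm loc}$ and differ from $-X$ by a uniformly bounded term. Their bounded complete orbits are uniformly bounded, so $F$ is realizable by Lemma 8.

For small $\varepsilon$ we have $\widetilde F(X)\cdot X<0$ when $1\le|X|\le R_0$. The complete orbits in $\mathbb B_{R_0}$ therefore lie in $\mathbb B_1$. Conversely, each complete orbit in $\mathbb B_1$ gives a bounded complete solution of (2). This proves the theorem for $\nu=1$. For general $\nu$, replace $u(t)$ by $\nu u(\nu t)$ and $f$ by $\nu^2f$. ∎

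### 4.3 Steady solutions and chaos

The next statement is immediate from Theorem 9 with $\varepsilon$ small.

**Corollary 10 (Steady solutions and structurally stable dynamics).** *If the zeros of $F$ are nondegenerate, the steady problem has exactly as many solutions as $F$ has zeros. If $F$ is structurally stable, the flow on the global attractor is orbit equivalent to that of $F$ on its maximal invariant set.*

**Corollary 11 (Chaos with a unique steady solution).** *Let $\Lambda$ be a closed connected manifold with a smooth transitive Anosov flow, and let $\nu,\varepsilon>0$. There are a polygon $\Omega$ and a force $f\in C_c^\infty(\Omega)^2$ such that:*

1) *the steady problem has exactly one solution, and this solution is unstable;*

2) *problem (1) has an asymptotically stable compact invariant set, homeomorphic to $\Lambda$, on which its flow is orbit equivalent to the Anosov flow;*

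3) *$\|u\|_{L^2(\Omega)}\le\varepsilon\nu$ on the global attractor.*

*In particular, (1) has positive topological entropy and infinitely many periodic solutions.*

*Proof.* Embed $\Lambda$ in the punctured open unit ball of $\mathbb R^d$, with codimension at least $2$. Extend the Anosov field without zeros to a tubular neighbourhood, contracting the normal directions. Set $F(X)=(X_1,X_2,-X_3,\dots,-X_d)$ near the origin and $F(X)=-X$ near the unit sphere.

The degrees of $F$ on the unit sphere and on a small sphere both equal $(-1)^d$, and the degree on the boundary of the tube is $0$. The remaining region is connected, so by Hopf's extension theorem $F$ extends to it without zeros.

Apply Theorem 9 with a small error. The field $\widetilde F$ has exactly one zero, which is unstable. By the stability of locally maximal hyperbolic sets [14], its maximal invariant set $\widetilde\Lambda$ in the tube is a hyperbolic attractor, orbit equivalent to $\Lambda$.

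It remains to prove that $\iota(\widetilde\Lambda)$ is asymptotically stable in $H$. Let $\mathcal N$ be a small closed neighbourhood of it. A bounded complete trajectory that stays in $\mathcal N$ for $t\le0$ lies in $\mathcal A$, and hence in $\iota(\widetilde\Lambda)$. If solutions starting arbitrarily close to $\iota(\widetilde\Lambda)$ reached $\partial\mathcal N$, their exit times would tend to infinity. Asymptotic compactness would then produce such a trajectory through a point of $\partial\mathcal N$, which is impossible. So nearby solutions remain in $\mathcal N$, and their $\omega$-limit sets lie in $\iota(\widetilde\Lambda)$. ∎

Geodesic flows of closed hyperbolic manifolds give such attractors of arbitrarily large dimension.

**Remark 12 (Steady computations).** In the setting of Corollary 11, the convergence theorem of [5, Section 4.2] applies to the whole sequence of HHO solutions. Their limit is nevertheless unstable, and an open set of initial data leads to flows that never approach it. By Corollary 10, smallness of $\|u\|_{L^2}/\nu$ does not imply uniqueness with any threshold independent of the domain.

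**Remark 13 (Limits of the result).** The polygon is multiply connected and has very small holes. We do not treat a prescribed domain, such as the square, or three space dimensions. The field $F$ is realized only approximately, so only properties that persist under $C^1$ perturbations are transferred.

## 5 Properties of the cell and of the network

Let $\langle v\rangle(r)$ be the mean of $v$ on the circle of radius $r$. For solenoidal $v$ we have $(\partial_1-i\partial_2)v=i\omega_v$. Writing this in polar coordinates and averaging gives

$$\partial_r\langle v\rangle=\frac1{2\pi}\int_0^{2\pi}\omega_v\,e_\theta\,d\theta. \tag{18}$$

With $s:=\log r$, a direct computation also gives

$$v=\nabla^\perp\big(r\,c(s)\cdot e_\theta\big)\quad\Longrightarrow\quad\omega_v=r^{-1}(2c_s+c_{ss})\cdot e_\theta. \tag{19}$$

### 5.1 Stokeslets

*Proof of Proposition 3.* 1) *Coupling with the arms.* Near the origin, the vorticity of $\widehat\Phi_\xi$ is $\xi\cdot e_\theta/(2\pi r)$. By (18), $a(\Phi_\xi,v)=-\xi\cdot v(0)$ for all $v\in V(G_0)$ that are smooth near the origin.

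Let $\mathsf P:=\frac34(1-x_2^2)_+e_1$. Let $u=\mathsf P+z$, with $z\in V(G_0)$, satisfy $a(u,v)=0$ for all $v\in V(G_0)$, and let $q$ be its fluxes. Then $a(\Phi_\xi,u)=0$ and $u-h(q)\in V(G_0)$, so

$$a(\Phi_\xi,h(q))=\xi\cdot u(0).$$

By symmetry, $u_1$ is even in each variable and $u_2(0)=0$. Vertical flux is handled by rotation, and an odd $h(q)$ contributes zero. The formula therefore holds with $\varpi=u_1(0)$, and it remains to show that this number is positive.

Let $K_0:=(-1,1)^2$ and $y:=z+\mathsf P/2$. By (5), $\|z\|^2=-\int_{K_0}\nabla\mathsf P:\nabla z$. Hence

$$\int_{K_0}|\nabla y|^2\le\tfrac14\int_{K_0}|\nabla\mathsf P|^2=\tfrac34.$$

The flux of $y$ through each side $x_1=\pm1$ is $\frac12$. Integrating by parts, the mean of $y_1$ over $K_0$ is $\frac14-\frac14\int_{K_0}x_1\partial_1y_1$.

The function $y_1$ is biharmonic in $K_0$, so $y_1(0)=\int\mathsf w\,y_1$ with $\mathsf w:=\pi^{-1}(4-6r^2)\mathbf 1_{r<1}$. We have $\int_{K_0}(\mathsf w-\frac14)^2=\frac4\pi-\frac14$. For functions on $K_0$ that are even in each variable, the Poincaré–Wirtinger constant is $1/\pi$. Therefore

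$$\big|y_1(0)-\tfrac14\big|\le\Big(\frac1{\sqrt{12}}+\frac1\pi\sqrt{\frac4\pi-\frac14}\Big)\frac{\sqrt3}2<0.54,$$

and $u_1(0)=\frac38+y_1(0)>0.08$.

2) *Controllability.* Write $\Phi_j:=\Phi_{e_j}$, with vorticity $\omega_j$ and pressure $p_j$. If the claim fails, then by (3) there is a matrix $(c_{ij})\ne0$ with

$$\operatorname{curl}\sum_{i,j}c_{ij}(\nabla\Phi_j+\nabla\Phi_j^{\rm T})\Phi_i=0\quad\text{in }G_0\setminus\{0\}.$$

By (6), along each ray from the origin the left-hand side is $\frac{\log r}{4\pi}\sum c_{ij}\partial_i\omega_j$ plus a function meromorphic at $r=0$. The coefficient of the logarithm is also meromorphic, so it vanishes. By analyticity,

$$\sum_{i,j}c_{ij}\partial_i\omega_j=0\quad\text{in }G_0\setminus\{0\}.$$

The singular part of $(\omega_1,\omega_2)$ is $(2\pi)^{-1}\nabla^\perp\log r$. This forces $c_{11}=c_{22}$ and $c_{12}=-c_{21}$. Since $\nabla p_2=\nabla^\perp\omega_2$, the identity becomes

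$$(c_{11}\partial_1-c_{12}\partial_2)(\omega_1-p_2)=0.$$

The harmonic function $\omega_1-p_2$ is thus affine. By interior regularity its gradient tends to zero along the axes, so it is constant. Up to a constant, $p_2$ is then square integrable in the arms.

Test the Stokes equations for $\Phi_2$ with $h(q)$ times a scalar cutoff at distance $k$, and let $k\to\infty$. This gives $a(\Phi_2,h(q))=0$ for all $q$, contradicting point 1). ∎

### 5.2 Vortex

*Proof of Proposition 4.* Let $\sigma:=1+\alpha s$, so that the annulus $\rho<r<1$ is $0<\sigma<1$. Primes denote $d/d\sigma$. For $|\lambda_1|\le\frac14$ and $|\lambda_2|\le\alpha^{1/2}$ set

$$U:=4\pi\alpha\,\beta\gamma\,\frac{e_\theta}r,\qquad\beta:=\beta_0(-s)\beta_0(s+1/\alpha),\qquad\gamma:=1+\lambda_1+\lambda_2\sigma,$$

and $L:=a+\mathcal B_U$. Then $|U|_2\le C\alpha^{1/2}$. The parameters $\lambda_1,\lambda_2$ are chosen in Step 3.

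**Step 1.** *The averaged form.* In this step, error terms are multiplied by the $\|\cdot\|_K$-norms of the fields involved. Let $k_v:=\sqrt{4\pi\alpha}\,\langle v\rangle$. By (18) and Bessel's inequality,

$$\int_0^1|k_v'|^2\,d\sigma\le\int_K\omega_v^2. \tag{20}$$

The Poincaré inequality, applied at the scales $1$ and $\rho$, gives $k_v=O(\alpha^{1/2})$ on $[0,\alpha]\cup[1-\alpha,1]$.

Since $|U|\le C\alpha/r$, the Poincaré inequality on circles allows us to replace $w$ by $\langle w\rangle$ in (3), with an error $O(\alpha)$. For any vector $e$,

$$(e\cdot\nabla)v\cdot U=(U\cdot\nabla)v\cdot e+\omega_v\,ie\cdot U,$$

and $(U\cdot\nabla)v$ has zero mean on circles. Using (18) we find

$$\mathcal B_U(w,v)=-2\pi\int_0^1\gamma\,ik_w\cdot k_v'\,d\sigma+O(\alpha). \tag{21}$$

Here $\beta$ has been dropped, which costs $O(\alpha)$ by the bound at the ends. An integration by parts gives

$$\mathcal B_U(w,v)-\mathcal B_U(v,w)=2\pi\lambda_2\int_0^1ik_w\cdot k_v\,d\sigma+O(\alpha). \tag{22}$$

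Expand $k_v'=\sum_j\ell_j(v)e^{2\pi ij\sigma}$ and set $\ell:=\ell_1$. Since $\ell_0(v)=k_v(1)-k_v(0)=O(\alpha^{1/2})$, formula (21) becomes

$$\mathcal B_U(w,v)=-(1+\lambda_1)\sum_{j\ne0}\frac{\ell_j(w)\cdot\ell_j(v)}j+O(\alpha^{1/2}). \tag{23}$$

Together with (20), this proves point 1) except for the bound on the skew part. In particular, $L(z,z)\ge\frac14\|z\|^2$ for $z\in V(G)$ with $\ell(z)=0$.

**Step 2.** *Approximate modes.* Let

$$\widehat\varphi_\xi:=\nabla^\perp(r\,c\cdot e_\theta),\qquad c:=(4\pi\alpha)^{-1/2}\,\beta\,\xi\,\frac{e^{2\pi i\sigma}-1}{2\pi i}.$$

By (18) and (19), for $v\in V(G)$,

$$a(\widehat\varphi_\xi,v)=\int_0^1k_{\widehat\varphi_\xi}'\cdot k_v'\,d\sigma,\qquad k'_{\widehat\varphi_\xi}=\xi e^{2\pi i\sigma}+O(\alpha^{1/2}|\xi|)\quad\text{in }L^2(0,1).$$

So $\|\widehat\varphi_\xi\|\le C|\xi|$, and (23) gives

$$L(\widehat\varphi_\xi,v)=-\lambda_1\,\xi\cdot\ell(v)+O(\alpha^{1/2})|\xi|\|v\|.$$

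By the Lax–Milgram lemma there is a unique $\varphi_\xi\in\widehat\varphi_\xi+\ker\ell$ such that $L(\varphi_\xi,\cdot)$ vanishes on $\ker\ell$. It satisfies $\|\varphi_\xi-\widehat\varphi_\xi\|\le C\alpha^{1/2}|\xi|$. The fields $\varphi_\xi$ form a complement of $\ker\ell$ in $V(G)$.

**Step 3.** *Tuning.* The rotation $v\mapsto iv(-i\,\cdot)$ preserves $L$ and maps $\varphi_\xi$ to $\varphi_{i\xi}$. Hence $\varphi_\xi$ is even, and $L(\varphi_\xi,\varphi_{\xi'})=(D\xi)\cdot\xi'$ for a complex number $D$ that depends continuously on $(\lambda_1,\lambda_2)$. Step 2 and (22) give

$$\operatorname{Re}D=-\lambda_1+O(\alpha^{1/2}),\qquad2\operatorname{Im}D=2\pi\lambda_2\int_0^1|k_{\varphi_1}|^2\,d\sigma+O(\alpha)=\frac{\lambda_2}\pi+O(\alpha).$$

By the Poincaré–Miranda theorem, $D$ vanishes at some point of the parameter rectangle. Let $U_\alpha$ be the corresponding field. Then $L(\varphi_\xi,\cdot)=0$ on $V(G)$. Also $\lambda_2=O(\alpha)$, so (22) completes the proof of point 1).

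Define $\phi_\xi:=(4\pi\alpha)^{-1/2}\varphi_\xi$ and $\widehat\phi_\xi:=(4\pi\alpha)^{-1/2}\widehat\varphi_\xi$. The profile $\tilde c:=(4\pi\alpha)^{-1/2}c$ satisfies $|\tilde c|\le C|\xi||s|$ and $|\tilde c_s|+|\tilde c_{ss}|\le C|\xi|$. The bounds in point 2) follow. They imply uniform bounds on $\phi_\xi$ in $L^2\cap L^8$ and on $\nabla\widehat\phi_\xi$ in $L^{8/5}$.

**Step 4.** *Corrector and decay.* The form $L$ is coercive on odd fields, and $|B(\phi_\xi,\phi_\xi,v)|\le|\phi_\xi|_4^2\|v\|$. This defines $\chi_\xi$ by testing with odd fields. For even test fields, both sides of its equation vanish.

Let $v$ be $\phi_\xi$ or $\chi_\xi$, and let $e(k)$ be its Dirichlet energy outside $[-k,k]^2$. Then $e(2)\le C$. Testing the equation for $v=\phi_\xi$ with $v-T_kv$ gives

$$e(k+1)\le C\big(e(k)-e(k+1)\big),$$

so $e$ decays exponentially. For $v=\chi_\xi$ the same inequality holds with an additional term $Ce^{-k/C}$. This proves point 4).

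**Step 5.** *The limit $\alpha\to0$.* The profile $\tilde c$ converges, with its derivatives, to $\beta_0(-s)\xi s/(4\pi)$. Thus $\widehat\phi_\xi\to\widehat\Phi_\xi$ in $L^2$, and smoothly away from the origin. If $v\in V(G_0)$ vanishes near the origin, then

$$a(\phi_\xi,v)=-\mathcal B_{U_\alpha}(\phi_\xi,v)=O(\alpha).$$

Every weak limit of $y_\xi$ in $V(G_0)$ therefore equals $\Phi_\xi-\widehat\Phi_\xi$. The convergence is strong in $L^2$ by local compactness and point 4). This proves point 2).

The cubic forms in point 3) have bounded coefficients by the estimates of Step 3, so they converge along a sequence. Their value at $\xi'=\xi$ is

$$-B(\phi_\xi,\phi_\xi,\chi_\xi)=L(\chi_\xi,\chi_\xi)\ge\tfrac14\|\chi_\xi\|^2.$$

Finally, (7) gives $\frac12|\xi|^2\le B(\phi_\xi,\phi_\xi,\psi)=-L(\chi_\xi,\psi)\le C\|\chi_\xi\|$ for small $\alpha$. This proves point 3). ∎

### 5.3 Network

*Proof of Proposition 5.* 1) *Embeddings.* The channels have width $2$, so the Poincaré and Sobolev constants are uniform. If $w=\phi(\xi)+z$ with $z\in V_0$, then $|\xi|\le C\alpha^{1/2}\|w\|$, and hence $\|w\|_*\le C\|w\|$.

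By Proposition 4, any $v\in V(\Omega)$ is a sum $\widehat v+v_1$, where $\widehat v$ is a sum of translates of fields $\widehat\phi_{\xi_S}$, and

$$|\widehat v|_8+|\nabla\widehat v|_{8/5}+\|v_1\|\le C\|v\|_*.$$

This gives the Lebesgue bounds, together with

$$|(w\cdot\nabla)v|_{4/3}\le|w|_8|\nabla\widehat v|_{8/5}+|w|_4\|v_1\|.$$

It also shows that $\nabla v$ is bounded in $L^2$ by $C\|v\|_*$ outside the unit discs around the sites. A flux is constant along its channel, so $\tau^{-2}|q(w)|^2\le C|w|_2^2$.

2) *Modes.* Work near one site, and let $q$ be the four fluxes of $v$ there. The field $v':=T_{1/\tau-3}(v-h(q))$ belongs to $V(G)$. We have $v=v'+h(q)$ on the support of $T\phi_\xi$, where $T:=T_{1/(2\tau)}$. Using $L(\phi_\xi,v')=0$, formula (5), and the vanishing of $h(q)$ in the unit disc, we get

$$\mathcal L(T\phi_\xi,v)=a(T\phi_\xi-\phi_\xi,v')+a(\phi_\xi,h(q)).$$

The first term is $O(e^{-1/(C\tau)})|\xi|\|v\|_*$, and the second is given by (9). This proves the formula for $\mathcal L(\phi(\xi),v)$.

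The formula for $\mathcal L(v,\phi(\xi))$ follows at once when $v$ is in the range of $\phi$, since both flux terms then vanish. For $v\in V_0$, exchanging the arguments costs at most

$$C\alpha\|\phi(\xi)\|\|v\|\le C\alpha^{1/2}|\xi|\|v\|_*\le C\tau^3|\xi|\|v\|_*.$$

3) *Stability and boundedness.* Summing the local bounds of Proposition 4 over the sites shows that $\mathcal L$ is bounded on $V_0$, and that $\mathcal L(z,z)\ge\frac14\|z\|^2$ there. The remaining terms are estimated by points 1) and 2) and Young's inequality.

4) *Correctors.* Let $q^0:=-\frac23\varpi\tau J^{\rm T}\xi$. Let $h^0$ be a solenoidal field with these fluxes that is a translate of $h$ near each site, a Poiseuille flow in the straight parts, and a multiple of a fixed Lipschitz field in each bend. Then $|h^0|+|\nabla h^0|\le C\tau$ pointwise and $\|h^0\|\le C$. By (5) and the lengths of the channels,

$$\mathcal L(h^0,v)=\tfrac32\tau^{-2}q^0\cdot q(v)+O(\tau)\|v\|_*=-\tau^{-1}\mathcal L(\phi,v)+O(\tau)\|v\|_*.$$

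Let $\chi:=\sum_S(T\chi_{\xi_S})(\cdot-S)$. Decompose $v=v'+h(q)$ near each site as in point 2). The contribution of $v'$ to $\mathcal L(\chi,v)+B(\phi,\phi,v)$ is exponentially small, by the equation for $\chi_{\xi_S}$. That of $h(q)$ is $O(|q|)$. Hence

$$\mathcal L(\chi,v)=-B(\phi,\phi,v)+O(\tau)\|v\|_*.$$

Set $\zeta_0:=h^0+\chi$. The field $\chi$ has zero fluxes, and it is orthogonal to $\phi'$ by parity. The field $h^0$ vanishes in the unit discs and is $O(\tau)$ together with its gradient, so it contributes $O(\tau)$ to $(\zeta_0,\phi')$ and to the two trilinear terms. The limit of these terms is then given by points 3) and 4) of Proposition 4. ∎
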